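\documentclass[10pt, a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath, amsthm, amssymb}

\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\HH}{HH}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\pf}[1]{\langle\!\langle #1 \rangle\!\rangle}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\title[Counterexamples to Gersten's conjecture]{Counterexamples to Gersten's conjecture for Milnor $K$-theory and for Witt rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the Milnor $K$-groups of a regular local ring need not inject into those of its fraction field, in any degree $n \geq 3$ and any positive residue characteristic, and that the kernel can contain elements of infinite order. This disproves Gersten's conjecture for Milnor $K$-theory and the rational form of Gersten's conjecture for Quillen $K$-theory. We also show that injectivity fails for the Witt ring of a dyadic regular local ring.
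\end{abstract}

\maketitle

\section{Introduction}

Let $A$ be a regular local ring with fraction field $F$. Gersten's conjecture \cite{GERSTEN} predicts, among other things, that $K_n(A) \rightarrow K_n(F)$ is injective. For rings containing a field, this was proved by Quillen and Panin \cite{QUILLEN, PANIN}. Gillet and Levine reduced the case of smooth algebras over a discrete valuation ring to that of discrete valuation rings \cite{GILLET_LEVINE}. The same conjecture is made for the Milnor $K$-groups $K_n^M(A)$ when the residue field is infinite, and Kerz proved it for rings containing a field \cite{KERZ}.

The first counterexamples were found recently, among \emph{ramified} rings, that is, those whose residue characteristic $p$ is a nonzero element of $\mm^2$. Feld showed that injectivity can fail with finite coefficients \cite{FELD}. The preprint \cite{OPENAI} constructs a two-dimensional ring of mixed characteristic $(0,5)$ for which $K_5(A) \rightarrow K_5(F)$ is not injective. To our knowledge, the conjecture for Milnor $K$-theory and the conjecture with rational coefficients have remained open. In this article we disprove both.

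\begin{thm}\label{thm:milnor}
For every prime $p$ and every $n \geq 3$, there exist a two-dimensional regular local ring $A$, essentially of finite type over $\Z$ and with infinite residue field of characteristic $p$, and an element of $K_n^M(A)$ which vanishes in $K_n^M(F)$ but has nonzero image in $K_n(A)/p$. Thus neither $K_n^M(A) \rightarrow K_n^M(F)$ nor $K_n(A) \rightarrow K_n(F)$ is injective, integrally or modulo $p$.
\end{thm}

For $p=2$ and $n=3$, one can take $A=\Z[u,x,y]_{(2,x-1,y)}/(x^2+1-uy^2)$. The bound on $n$ is optimal for Quillen $K$-theory, since van der Kallen proved injectivity for $K_2$ in dimension two \cite{VDK_K2}. The dimension is optimal for the statement modulo $p$, by \cite[\S 8]{GEISSER_LEVINE}.

\begin{thm}\label{thm:rational}
For every prime $p \geq 7$, there exists a three-dimensional regular local ring $B$ with infinite residue field of characteristic $p$ such that $K_3^M(B) \otimes \Q$ and $K_3(B) \otimes \Q$ do not inject into the corresponding groups of its fraction field.
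\end{thm}

The analogous question for the Witt ring $W(A)$ of symmetric bilinear spaces goes back to Knebusch \cite{KNEBUSCH_LECTURES} and to Craven, Rosenberg, and Ware \cite{CRW}. Injectivity holds for discrete valuation rings. If $2$ is a unit, it is known in many further cases, for example in dimension at most four \cite{BALMER_WALTER}. Without this assumption it already fails in dimension two.

\begin{thm}\label{thm:witt}
Let $A$ be a two-dimensional regular local ring with $2 \in \mm^2$. Suppose that the class of $2$ in $\mm^2/\mm^3$ is an anisotropic binary quadratic form over $A/\mm$. Then $W(A) \rightarrow W(F)$ is not injective. If $A/\mm$ is infinite, then $K_2\Sp(A) \rightarrow K_2\Sp(F)$ is not injective either.
\end{thm}

Our method comes from Sch\"appi's counterexample to the Hermite ring conjecture \cite{SCHAEPPI}, which builds on an argument of Gubeladze \cite{GUBELADZE}. Sch\"appi proves that an explicit product of Steinberg symbols is nontrivial by evaluating it in the Artinian ring $k[s,t]/(s,t)^2$, where $k$ is an imperfect field of characteristic $2$. The class survives there because a certain unit is not a square. A ramified regular local ring has Artinian quotients of just this kind. Moreover, its defining equation can be chosen so that a given symbol becomes a Steinberg relation in the fraction field.

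The proofs thus have two ingredients. In \S\ref{section:symbol} we construct a symbol which vanishes in the fraction field. In \S\ref{section:quotient} we show that it survives in $k[t,y]/(t^2,y^p)$, using a unit which is not a $p$-th power. An Artinian quotient of characteristic $p$ only gives information about $p$-torsion, so in \S\ref{section:period} we replace it by a $p$-adic integral. In \S\ref{section:forms} we treat bilinear forms, using the homomorphism $K_2\Sp(A) \rightarrow W(A)$ of \cite{SCHAEPPI} and an observation of Knebusch \cite{KNEBUSCH}. The theorems are deduced in \S\ref{section:counterexamples}.

\section{The symbol}\label{section:symbol}

For a commutative ring $R$, the ring $K^M_\ast(R)$ is the tensor algebra of $R^\times$ modulo the elements $a \otimes (1-a)$ with $a, 1-a \in R^\times$. There are natural ring homomorphisms
\[
K^M_\ast(R) \rightarrow K_\ast(R) \quad \text{and} \quad \dlog \colon K^M_\ast(R) \rightarrow \Omega^\ast_R,
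\]
where $\Omega^\ast_R$ denotes absolute differential forms. Over a field, symbols are anticommutative, and we have $\{a,-a\}=0$ and $2\{a,a\}=0$.

If $R$ is local and $a,b \in \mm$, we put
\[
\sigma(a,b)=\Bigl\{ -\frac{1-a}{1-b}, \frac{1-ab}{1-b} \Bigr\} \in K_2^M(R).
\]
This is the usual expression of a Dennis--Stein symbol \cite{DENNIS_STEIN} as a symbol of units.

\begin{lemma}\label{lemma:sigma}
We have $\dlog \sigma(a,b)=-(1-ab)^{-1}\, da \wedge db$. If $R$ is a domain with fraction field $F$ and $a,b \neq 0$, then $\sigma(a,b)=\{a,1-ab\}$ in $K_2^M(F)$.
\end{lemma}

\begin{proof}
Write $\sigma(a,b)=\{w,v\}$ for the symbol displayed above. Then $1-v=bw$, so $\{v,bw\}=0$ in $K_2^M(F)$. It follows that
\[
\{w,v\}=\{v,b\}=\{1-ab,b\}=\{a,1-ab\}.
\]
It suffices to check the formula for $\dlog$ over the ring obtained from the polynomial ring $\Z[a,b]$ by inverting $1-a$, $1-b$, and $1-ab$. There $\Omega^2$ is free, so the formula follows from the identity just proved in the fraction field.
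\end{proof}

We now fix a prime $p$. The next lemma provides the equation of our rings. Relations of the type (c) are a classical source of elements in Bloch groups. The polynomial used to choose $m$ is essentially the finite logarithm studied in \cite{KONTSEVICH}.

\begin{lemma}\label{lemma:data}
There exist integers $m$ and $N$ prime to $p$, a polynomial $f \in \Z[X]$, and an element $c \in \Z[X]_{(p,X-m)}$ with the following properties, where $T=X-m$ and $h=1-fc$:
\begin{enumerate}
\item[(a)] $f \in (p,T^2)$, and $p^2$ does not divide $f(m)$;
\item[(b)] the form $c\, dT$ is nonzero in $\Omega^1_{\Fp[T]/(T^2)}$;
\item[(c)] $N\{X,h\}=0$ in $K_2^M\bigl(\Q(X)\bigr)$.
\end{enumerate}
If $p$ is odd, then $N=1$ and $f''(m)$ is prime to $p$.
\end{lemma}

\begin{proof}
For $p=2$ we take $m=1$, $N=3$, $f=X^2+1$, and $c=(1+X)/X^3$. Then $f=T^2+2T+2$, which gives (a). We have $c \equiv T$ modulo $(2,T^2)$, and $\Omega^1_{\mathbb{F}_2[T]/(T^2)}$ is free on $dT$, which gives (b). Finally,
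\[
h=-\frac{1+X+X^2}{X^3}=\frac{1-X^3}{(1-X)(-X)^3},
\]
so $3\{X,h\}=\{X^3,1-X^3\}-3\{X,1-X\}-9\{X,-X\}=0$.

Now let $p$ be odd. The integral polynomial $\bigl(X^p+(1-X)^p-1\bigr)/p$ has degree less than $p$ and linear coefficient $-1$. Hence it does not vanish identically on $\Fp$. It does vanish at $0$ and $1$, so there exists $2 \leq m \leq p-1$ with
\[
m^p+(1-m)^p \not\equiv 1 \pmod{p^2}.
\]
We take $N=1$, $f=(1-X)^{(m-1)(p-1)}-X^{m(p-1)}$, and $c=(1-X)^{-(m-1)(p-1)}$. Then $c$ is a unit, which gives (b). We have
\[
h=X^{m(p-1)}(1-X)^{(1-m)(p-1)},
\]
so $\{X,h\}=m(p-1)\{X,X\}=0$ because $p-1$ is even.

Since $m^{p-1}$ and $(1-m)^{p-1}$ are congruent to $1$ modulo $p$, we find that
\[
h(m) \equiv 1+m(m^{p-1}-1)+(1-m)\bigl((1-m)^{p-1}-1\bigr)=m^p+(1-m)^p \pmod{p^2}.
\]
Thus $f(m)$ is divisible by $p$ exactly once. The formula
\begin{equation}\label{eqn:dlogh}
\frac{h'}{h}=-\frac{(p-1)T}{X(1-X)}
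\end{equation}
shows that $h'(m)=0$ and that $h''(m)$ is a $p$-adic unit. Since $f=(1-h)/c$, it follows that $p$ divides $f'(m)$ but not $f''(m)$.
\end{proof}

We keep the choices made in this proof for the rest of the article.

\begin{prop}\label{prop:generic}
Let $R$ be a local domain of characteristic zero with residue characteristic $p$ and fraction field $F$. Let $x \in m+\mm$ be transcendental over $\Q$, and let $y,z \in \mm$ satisfy $f(x)=yz$. Then the element
\[
\xi=N\{x\} \cdot \sigma\bigl(y,zc(x)\bigr) \in K_3^M(R)
\]
vanishes in $K_3^M(F)$, and
\[
\dlog \xi=-\frac{N c(x)}{x\, h(x)}\, dx \wedge dy \wedge dz.
\]
\end{prop}

\begin{proof}
The elements $y$, $z$, and $c(x)$ are nonzero, and $1-yzc(x)=h(x)$. By Lemmas~\ref{lemma:sigma} and \ref{lemma:data}.(c), we have
\[
\xi=N\{x,y,h(x)\}=-N\{x,h(x),y\}=0
\]
in $K_3^M(F)$. The second claim follows from Lemma~\ref{lemma:sigma} and $dx \wedge dc(x)=0$.
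\end{proof}

Let $\Lambda$ be a discrete valuation ring with uniformizer $p$ and residue field $k$, and let $u \in \Lambda^\times$. We write $t=x-m$ and consider the rings
\begin{align*}
A_{\Lambda,u}&=\Lambda[x,y]_{(p,t,y)} / \bigl(f(x)-uy^p\bigr), \\
B_\Lambda&=\Lambda[x,y,z]_{(p,t,y,z)} / \bigl(f(x)-yz\bigr).
\end{align*}
In $A_{\Lambda,u}$ we put $z=uy^{p-1}$.

\begin{lemma}\label{lemma:regular}
The rings $A_{\Lambda,u}$ and $B_\Lambda$ are regular of dimension $2$ and $3$ respectively, and both satisfy the hypotheses of Proposition~\ref{prop:generic}.
\end{lemma}

\begin{proof}
Let $\mathfrak{n}$ be the maximal ideal of the localized polynomial ring. By Lemma~\ref{lemma:data}.(a), the defining equation is congruent to $f(m)$ modulo $\mathfrak{n}^2$, and $f(m) \notin \mathfrak{n}^2$. So the quotient is regular. Before localization, both quotient rings are free over $\Lambda[x]$. Hence $\Lambda[x]$ embeds in both rings, and $x$ is transcendental over $\Q$.
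\end{proof}

\section{Survival in an Artinian quotient}\label{section:quotient}

Let $n \geq 3$. Throughout this section we fix units $u_1, \ldots, u_{n-2} \in \Lambda^\times$ such that
\begin{equation}\label{eqn:independent}
du_1 \wedge \cdots \wedge du_{n-2} \neq 0 \quad \text{in } \Omega^{n-2}_k.
\end{equation}
For $n=3$, this says that $u_1$ is not a $p$-th power in $k$. We put $A=A_{\Lambda,u_1}$ and
\[
\xi_n=\xi \cdot \{u_2, \ldots, u_{n-2}\} \in K_n^M(A).
\]
The equation of $A$ lies in the ideal $(p,t^2,y^p)$, so
\[
S=A/(p,t^2,y^p)=\Fp[t]/(t^2) \otimes \Fp[y]/(y^p) \otimes k,
\]
where the tensor products are taken over $\Fp$.

We use the following facts about the Hochschild homology of a commutative $\Fp$-algebra $R$, taken over $\Fp$.
\begin{enumerate}
\item[(1)] There is a natural ring homomorphism $\varepsilon \colon \Omega^\ast_R \rightarrow \HH_\ast(R)$ which is bijective in degrees $0$ and $1$. It is bijective in all degrees if $R$ is a filtered colimit of smooth algebras, for example a field \cite[\S 1.3 and Theorem~3.4.4]{LODAY}.
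\item[(2)] The product $\HH_\ast(R) \otimes \HH_\ast(R') \rightarrow \HH_\ast(R \otimes R')$ is an isomorphism \cite[\S 4.2]{LODAY}.
\item[(3)] The Dennis trace $D \colon K_\ast(R) \rightarrow \HH_\ast(R)$ is multiplicative, and up to a universal sign it sends the class of a unit $a$ to $\varepsilon(da/a)$ (see \cite[\S 8.4]{LODAY} and \cite{BGT}).
\end{enumerate}
By (3), the composite $K_n^M(R) \rightarrow K_n(R) \rightarrow \HH_n(R)$ is $\pm \varepsilon \circ \dlog$.

\begin{thm}\label{thm:quotient}
The image of $\xi_n$ in $K_n(S)/p$ is nonzero.
\end{thm}

\begin{proof}
Since $\HH_n(S)$ is killed by $p$, it suffices to show that $\varepsilon(\dlog \xi_n) \neq 0$ in $\HH_n(S)$. In $S$ we have $h(x)=1$, and $dy \wedge dz=y^{p-1}\, dy \wedge du_1$. Proposition~\ref{prop:generic} therefore gives
\[
\dlog \xi_n=-N \Bigl(\frac{c(x)}{x}\, dt\Bigr) \wedge \bigl(y^{p-1}\, dy\bigr) \wedge \Bigl(du_1 \wedge \frac{du_2}{u_2} \wedge \cdots \wedge \frac{du_{n-2}}{u_{n-2}}\Bigr)
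\]
in $\Omega^n_S$. The three factors come from the three tensor factors of $S$. The first is nonzero by Lemma~\ref{lemma:data}.(b). The second is nonzero because $\Omega^1_{\Fp[y]/(y^p)}$ is free on $dy$. The third is nonzero by \eqref{eqn:independent}. By (1), all three remain nonzero in Hochschild homology, and by (2) so does their product. Finally, $N$ is prime to $p$.
\end{proof}

\section{A $p$-adic period}\label{section:period}

In this section we assume that $p \geq 7$. We let $\Lambda$ be the ring of Witt vectors of $\overline{\mathbb{F}}_p$ and put $B=B_\Lambda$. Our goal is to construct a homomorphism from $K_3^M(B)$ to a field of characteristic zero which does not vanish on $\xi$. It is obtained by integrating the form $\log a \dlog b \wedge \dlog c$ over a $p$-adic substitute for the vanishing cycle of $yz=f(x)$. Such logarithmic formulas go back to Bloch \cite{BLOCH}, and the resulting integral is a dilogarithm of the kind studied by Coleman \cite{COLEMAN}. We will not need their results.

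We normalize the valuation by $\ord(p)=1$. By Lemma~\ref{lemma:data} and Hensel's lemma, $f(m+t)$ has a quadratic Eisenstein factor in $\Z_p[t]$. Its roots $\theta_1, \theta_2$ satisfy
\begin{equation}\label{eqn:roots}
\ord(\theta_1)=\ord(\theta_2)=\ord(\theta_2-\theta_1)=\tfrac{1}{2}, \qquad \ord(\theta_1+\theta_2) \geq 1.
\end{equation}
Let $L$ be a finite extension of $\Lambda[1/p]$ containing $\theta_1$, $\theta_2$, and an element $\varpi$ of valuation $1/4$. Let $\mathcal{T}=L\langle r,q,q^{-1} \rangle$ be the Tate algebra with its Gauss norm, and put $r_i=\theta_i/\varpi$, so that $\lvert r_i \rvert<1$. We consider the closed subalgebra
\[
\mathcal{T}_0=\bigl\{ g \in \mathcal{T} \;\big|\; g(r_1,q) \in L\langle q^{-1} \rangle \text{ and } g(r_2,q) \in L\langle q \rangle \bigr\}.
\]

The elements
\[
t=\varpi r, \qquad y=q\,(t-\theta_1), \qquad z=q^{-1}\, \frac{f(m+t)}{t-\theta_1}
\]
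lie in $\mathcal{T}_0$ and satisfy $f(m+t)=yz$. They have norm less than $1$; for $z$, note that $f(m+t)/(t-\theta_1)$ is divisible by $t-\theta_2$ in $\mathcal{O}_L[t]$. They therefore define a $\Lambda$-algebra homomorphism $B \rightarrow \mathcal{T}_0$. It sends every unit $a$ to an element $\zeta(1+\mu)$, where $\zeta \in \Lambda$ is the Teichm\"uller lift of the residue class of $a$, and $\mu \in \mathcal{T}_0$ has norm less than $1$. Setting $\log a=\log(1+\mu)$ gives a homomorphism $\log \colon B^\times \rightarrow \mathcal{T}_0$ with $d(\log a)=da/a$. Here and below we use continuous differential forms on $\mathcal{T}$ over $L$.

For $g=\sum_j g_j(r) q^j \in \mathcal{T}$, we define
\[
\int g\, dr \wedge \frac{dq}{q}=\int_{r_1}^{r_2} g_0(r)\, dr \in L.
\]
The right hand side is computed termwise. It converges because $\lvert r_i \rvert<1$.

\begin{lemma}\label{lemma:stokes}
For $g, g' \in \mathcal{T}_0$ we have $\int dg \wedge dg'=0$.
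\end{lemma}

\begin{proof}
With $\delta=q\, \partial_q$ we have
\[
dg \wedge dg'=\bigl(\partial_r(g\, \delta g')-\delta(g\, \partial_r g')\bigr)\, dr \wedge \frac{dq}{q}.
\]
The second summand has no constant term in $q$. So the integral is the difference of the constant terms of $g\, \delta g'$ at $r=r_2$ and at $r=r_1$. At $r_2$, both $g$ and $g'$ are power series in $q$, and at $r_1$ both are power series in $q^{-1}$. In either case the constant term of $g\, \delta g'$ is zero.
\end{proof}

\begin{prop}\label{prop:regulator}
There is a homomorphism $\Pi \colon K_3^M(B) \rightarrow L$ with
\[
\Pi\{a_1,a_2,a_3\}=\int \log a_1\, \frac{da_2}{a_2} \wedge \frac{da_3}{a_3}.
\]
\end{prop}

\begin{proof}
The right hand side is multiplicative in each variable, and it vanishes if $a_3=1-a_2$. Suppose that $a_2=1-a_1$, and write $a_1=\zeta(1+\mu)$ as above. Then $1-\zeta$ is a unit of $\Lambda$, so the power series
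\[
\frac{-\zeta \log(1+M)}{1-\zeta-\zeta M} \in L[[M]]
\]
converges on the open unit disc. So does its formal primitive $\Psi$. Hence $\Psi(\mu) \in \mathcal{T}_0$, and the integrand equals $d\Psi(\mu) \wedge d(\log a_3)$. Its integral vanishes by Lemma~\ref{lemma:stokes}.
\end{proof}

\begin{thm}\label{thm:period}
We have $\ord \Pi(\xi)=3/2$. In particular, $\xi$ has infinite order in $K_3^M(B)$.
\end{thm}

\begin{proof}
By Lemma~\ref{lemma:sigma}, the following identity holds over the fraction field of $\mathcal{T}$:
\[
\dlog \sigma\bigl(y,zc(x)\bigr)=\frac{dy}{y} \wedge \frac{dh(x)}{h(x)}=\frac{dq}{q} \wedge \frac{dh(x)}{h(x)}.
\]
Since $N=1$, it follows that
\[
\Pi(\xi)=-\int_{\theta_1}^{\theta_2} \log(x)\, \frac{h'(x)}{h(x)}\, dt.
\]
We have $h(m+\theta_i)=1$, so the integral of $h'/h$ is zero. We may thus replace $\log x=\log m+\log(1+t/m)$ by its second summand. Using \eqref{eqn:dlogh}, we get
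\[
\frac{\Pi(\xi)}{p-1}=\int_{\theta_1}^{\theta_2} \frac{t \log(1+t/m)}{(m+t)(1-m-t)}\, dt=\sum_{j \geq 3} e_j\, \frac{\theta_2^j-\theta_1^j}{j},
\]
where $e_j$ is the coefficient of $t^{j-1}$ in the integrand. The denominator of the integrand is a unit of $\Z_p[[t]]$. Hence $e_3$ is a unit, and $\ord(e_j) \geq -\lfloor \log_p(j-2) \rfloor$, where $\log_p$ is the real logarithm to base $p$.

By \eqref{eqn:roots}, the element
\[
\theta_2^3-\theta_1^3=(\theta_2-\theta_1)\bigl((\theta_1+\theta_2)^2-\theta_1\theta_2\bigr)
\]
has valuation $3/2$, and so does the term with $j=3$. A term with $j \geq 4$ has valuation at least
\[
j/2-\lfloor \log_p(j-2) \rfloor-\ord(j).
\]
For $4 \leq j \leq p+1$, this bound is $j/2 \geq 2$, except for $j=p$, where it is $p/2-1 \geq 5/2$. For $j \geq p+2 \geq 9$, it is at least $j/2-2\lfloor \log_p j \rfloor \geq 5/2$. The term with $j=3$ therefore determines the valuation of the sum.
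\end{proof}

\section{Bilinear forms}\label{section:forms}

The \emph{Witt ring} $W(R)$ is the Grothendieck ring of nondegenerate symmetric bilinear spaces over $R$ modulo the metabolic ones, that is, those containing a direct summand $P$ with $P=P^\perp$. We write $\pf{v,w}=\langle 1,-v,-w,vw \rangle$.

In this section, $A$ is a ring as in Theorem~\ref{thm:witt}, with residue field $k$ and regular system of parameters $x,y$. We write
\[
2=\alpha x^2+\beta xy+\gamma y^2
\]
with $\alpha,\beta,\gamma \in A$. By assumption, the form $Q(\lambda,\mu)=\alpha \lambda^2+\beta \lambda\mu+\gamma \mu^2$ is anisotropic over $k$. In particular, $\alpha$ and $\gamma$ are units and $F$ has characteristic zero. We put
\[
a=\alpha x+\beta y, \qquad b=\gamma y, \qquad s=ay, \qquad s'=bx.
\]
These are nonzero elements of $\mm$, and $2=ax+by$. Write $\sigma(s,s')=\{w_0,v_0\}$ as in the definition of $\sigma$. We consider the two spaces
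\[
E=\begin{pmatrix} -s & 1 \\ 1 & -s' \end{pmatrix} \quad \text{and} \quad \pi=\pf{w_0,v_0}
\]
over $A$. The first is nondegenerate because its determinant is $ss'-1$.

\begin{lemma}\label{lemma:generically_hyperbolic}
We have $\sigma(s,s')=2\sigma(a,x)+2\sigma(y,b)$ in $K_2^M(F)$. Both $E$ and $\pi$ are hyperbolic over $F$.
\end{lemma}

\begin{proof}
From $by=2-ax$ we get $1-ss'=(1-ax)^2$ and $1-ax=-(1-by)$. Hence
\[
\{s,1-ss'\}=2\{ay,1-ax\}=2\{a,1-ax\}+2\{y,1-by\},
\]
and the first claim follows from Lemma~\ref{lemma:sigma}. It implies that the quaternion algebra $(w_0,v_0)$ over $F$ is split, so its norm form $\pi$ is hyperbolic. The binary form $E$ is isotropic, since its value on the vector $(x,y)$ is $xy(2-ax-by)=0$.
\end{proof}

We now pass to the Artinian ring $R=A/(x^2,y^2)$. Its socle is $k \cdot xy \neq 0$, and we have
\[
2=\beta xy, \qquad s=\alpha xy, \qquad s'=\gamma xy
\]
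in $R$. It follows that $2\mm_R=0$ and that every element of $\mm_R$ has square zero. Thus, for a space $V$ over $R$, the value $n(v) \in R$ of the form on $(v,v)$ only depends on the class of $v$ in $\overline{V}=V/\mm_R V$. The next lemma is a variant of Knebusch's theorem \cite[Theorem~8.2.1]{KNEBUSCH}, which plays the same role in \cite{SCHAEPPI}.

\begin{lemma}\label{lemma:knebusch}
If $V$ has rank $2d$ and is zero in $W(R)$, then $n$ vanishes on a $d$-dimensional subspace of $\overline{V}$.
\end{lemma}

\begin{proof}
There are metabolic spaces $M$ and $M'$ with $V \perp M \cong M'$. Let $P \subseteq \overline{M}$ and $P' \subseteq \overline{M'}$ be the reductions of Lagrangians, and let $e=\dim P$. Then $\dim P'=d+e$, and $n$ vanishes on $P$ and on $P'$. Inside $\overline{M'}$ we have $P^\perp=\overline{V} \oplus P$, and $P' \cap P^\perp=(P'+P)^\perp$ has dimension $d+\dim(P \cap P')$. The projection of $P' \cap P^\perp$ to $\overline{V}$ has kernel $P \cap P'$, so its image has dimension $d$. Since $n(v+l)=n(v)$ for $v \in \overline{V}$ and $l \in P$, the function $n$ vanishes on this image.
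\end{proof}

\begin{prop}\label{prop:forms_nontrivial}
Both $E$ and $\pi$ are nonzero in $W(R)$.
\end{prop}

\begin{proof}
For $E$ we have
\[
n(\lambda,\mu)=-s\lambda^2+2\lambda\mu-s'\mu^2=Q(\lambda,\mu)\, xy.
\]
This is nonzero on every nonzero vector of $\overline{E}$, so Lemma~\ref{lemma:knebusch} applies.

In $R$ we have $w_0=-(1+s+s')$ and $v_0=1+s'$, hence
\[
\pi=\langle 1,\; 1+s+s',\; -1-s',\; -1-s \rangle.
\]
If $\pi$ were zero in $W(R)$, then $n$ would vanish on a plane in $k^4$, and therefore on a nonzero vector $(0,\nu,\lambda,\mu)$. Reducing modulo $\mm_R$, we find that $\nu=\lambda+\mu$, so $(\lambda,\mu) \neq (0,0)$. But
\[
(1+s+s')(\lambda+\mu)^2-(1+s')\lambda^2-(1+s)\mu^2=s\lambda^2+2\lambda\mu+s'\mu^2=Q(\lambda,\mu)\, xy
\]
is nonzero, a contradiction.
\end{proof}

\section{Counterexamples}\label{section:counterexamples}

\begin{proof}[Proof of Theorem~\ref{thm:milnor}]
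Let $\Lambda=\Z[u_1,\ldots,u_{n-2}]_{(p)}$. Its residue field is the rational function field $\Fp(u_1,\ldots,u_{n-2})$, so \eqref{eqn:independent} holds. The ring $A=A_{\Lambda,u_1}$ is regular of dimension two by Lemma~\ref{lemma:regular}. The element $\xi_n$ vanishes in $K_n^M(F)$ by Proposition~\ref{prop:generic}, hence also in $K_n(F)$. Its image in $K_n(A)/p$ is nonzero by Theorem~\ref{thm:quotient}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rational}]
Let $B$ be the ring of \S\ref{section:period}. The element $\xi \in K_3^M(B)$ vanishes over the fraction field by Proposition~\ref{prop:generic}, and it has infinite order by Theorem~\ref{thm:period}. For a local ring with infinite residue field, the kernel of $K_n^M \rightarrow K_n$ is killed by $(n-1)!$ (see \cite[\S 4]{NESTERENKO_SUSLIN}). So the image of $\xi$ in $K_3(B)$ has infinite order as well.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:witt}]
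The class of $E$ is a nonzero element of the kernel of $W(A) \rightarrow W(F)$, by Lemma~\ref{lemma:generically_hyperbolic} and Proposition~\ref{prop:forms_nontrivial}.

Now assume that the residue field is infinite. We write $[v,w] \in K_2\Sp(A)$ for the symplectic Steinberg symbol of two units. Up to a universal sign, its image in $K_2(A)$ is $\{v,w\}$. By \cite[Corollary~4.7]{SCHAEPPI}, every local ring with infinite residue field has a natural homomorphism $\rho \colon K_2\Sp \rightarrow W$ with $\rho[v,w]=\pf{v,w}$. By a theorem of Suslin \cite[\S 6]{SUSLIN}, the resulting map $K_2\Sp(F) \rightarrow K_2(F) \times W(F)$ is injective for a field $F$ of characteristic zero.

Write $\sigma(a,x)=\{w_1,v_1\}$ and $\sigma(y,b)=\{w_2,v_2\}$ as symbols of units of $A$, and put
\[
\eta=[w_0,v_0]-[w_1^2,v_1]-[w_2^2,v_2] \in K_2\Sp(A).
\]
Since $\langle 1,-w_i^2 \rangle$ is metabolic, we have $\rho(\eta)=\pi$. So $\eta \neq 0$ by Proposition~\ref{prop:forms_nontrivial}. By Lemma~\ref{lemma:generically_hyperbolic}, the images of $\eta$ in $K_2(F)$ and in $W(F)$ are both zero. Hence $\eta$ vanishes in $K_2\Sp(F)$.
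\end{proof}

Theorem~\ref{thm:witt} applies for example to the rings
\[
\Z[x,y]_{(2,x,y)}/(x^2+xy+y^2-2) \quad \text{and} \quad \Z[u,x,y]_{(2,x,y)}/(x^2+uy^2-2)
\]
and to their completions. The second ring has infinite residue field $\mathbb{F}_2(u)$.

Because our classes are detected in Artinian quotients, they also give counterexamples among complete rings.

\begin{cor}
Let $p$ be a prime.
\begin{enumerate}
\item[(i)] For every $d \geq 2$, there exists a complete regular local ring of dimension $d$ and residue characteristic $p$ for which injectivity fails for $K_n^M$ and for $K_n$ in all degrees $n \geq 3$.
\item[(ii)] For every field $k$ of characteristic $p$, there exists a complete regular local ring of dimension three with residue field $k$ for which injectivity fails for $K_3^M$ and for $K_3$.
\end{enumerate}
\end{cor}

\begin{proof}
For (i), let $\Lambda=\Z[u_1,u_2,\ldots]_{(p)}$ and let $\widehat{A}$ be the completion of $A_{\Lambda,u_1}$. The map $A_{\Lambda,u_1} \rightarrow S$ factors through $\widehat{A}[[w_1,\ldots,w_{d-2}]]$. So all the $\xi_n$ remain nonzero over this ring, and they vanish over its fraction field, which contains $F$.

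For (ii), let $\Lambda_0$ be a Cohen ring of $k$ and let $\Lambda=\Lambda_0[u]_{(p)}$. Sending $z$ to $uy^{p-1}$ defines a local homomorphism $B_{\Lambda_0} \rightarrow A_{\Lambda,u}$ which takes $\xi$ to $\xi$. The composite with $A_{\Lambda,u} \rightarrow S$ factors through the completion of $B_{\Lambda_0}$. The claim now follows from Proposition~\ref{prop:generic} and Theorem~\ref{thm:quotient}.
\end{proof}

All our examples are ramified and have dimension at least two. They leave open the integral conjecture for discrete valuation rings, and they say nothing about Witt rings of regular local rings in which $2$ is a unit.

\begin{thebibliography}{99}

\bibitem{BALMER_WALTER} P.~Balmer and C.~Walter, \emph{A Gersten--Witt spectral sequence for regular schemes}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{35} (2002).

\bibitem{BLOCH} S.~Bloch, \emph{$K_2$ of Artinian $\Q$-algebras, with application to algebraic cycles}, Comm. Algebra \textbf{3} (1975).

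\bibitem{BGT} A.~Blumberg, D.~Gepner, and G.~Tabuada, \emph{Uniqueness of the multiplicative cyclotomic trace}, Adv. Math. \textbf{260} (2014).

\bibitem{COLEMAN} R.~Coleman, \emph{Dilogarithms, regulators and $p$-adic $L$-functions}, Invent. Math. \textbf{69} (1982).

\bibitem{CRW} T.~Craven, A.~Rosenberg, and R.~Ware, \emph{The map of the Witt ring of a domain into the Witt ring of its field of fractions}, Proc. Amer. Math. Soc. \textbf{51} (1975).

\bibitem{DENNIS_STEIN} R.~K. Dennis and M.~R. Stein, \emph{$K_2$ of discrete valuation rings}, Adv. Math. \textbf{18} (1975).

\bibitem{FELD} N.~Feld, \emph{Finite-coefficient Gersten injectivity fails in ramified mixed characteristic}, arXiv:2608.05005.

\bibitem{GEISSER_LEVINE} T.~Geisser and M.~Levine, \emph{The $K$-theory of fields in characteristic $p$}, Invent. Math. \textbf{139} (2000).

\bibitem{GERSTEN} S.~M. Gersten, \emph{Some exact sequences in the higher $K$-theory of rings}, Lecture Notes in Math. \textbf{341}, Springer, 1973.

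\bibitem{GILLET_LEVINE} H.~Gillet and M.~Levine, \emph{The relative form of Gersten's conjecture over a discrete valuation ring: the smooth case}, J. Pure Appl. Algebra \textbf{46} (1987).

\bibitem{GUBELADZE} J.~Gubeladze, \emph{Nontriviality of $SK_1(R[M])$}, J. Pure Appl. Algebra \textbf{104} (1995).

\bibitem{VDK_K2} W.~van der Kallen, \emph{The $K_2$'s of a $2$-dimensional regular local ring and its quotient field}, Comm. Algebra \textbf{4} (1976).

\bibitem{KERZ} M.~Kerz, \emph{The Gersten conjecture for Milnor $K$-theory}, Invent. Math. \textbf{175} (2009).

\bibitem{KNEBUSCH} M.~Knebusch, \emph{Grothendieck- und Wittringe von nichtausgearteten symmetrischen Bilinearformen}, S.-B. Heidelberger Akad. Wiss. Math.-Natur. Kl. (1969/70).

\bibitem{KNEBUSCH_LECTURES} M.~Knebusch, \emph{Symmetric bilinear forms over algebraic varieties}, Queen's Papers in Pure and Appl. Math. \textbf{46}, 1977.

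\bibitem{KONTSEVICH} M.~Kontsevich, \emph{The $1\frac{1}{2}$-logarithm}, appendix to P.~Elbaz-Vincent and H.~Gangl, \emph{On poly(ana)logs I}, Compositio Math. \textbf{130} (2002).

\bibitem{LODAY} J.-L. Loday, \emph{Cyclic homology}, Grundlehren Math. Wiss. \textbf{301}, Springer.

\bibitem{NESTERENKO_SUSLIN} Yu.~P. Nesterenko and A.~A. Suslin, \emph{Homology of the general linear group over a local ring, and Milnor's $K$-theory}, Izv. Akad. Nauk SSSR Ser. Mat. \textbf{53} (1989).

\bibitem{OPENAI} OpenAI, \emph{An integral counterexample to Gersten's conjecture}, preprint, September 2026, github.com/openai/math.

\bibitem{PANIN} I.~Panin, \emph{The equicharacteristic case of the Gersten conjecture}, Tr. Mat. Inst. Steklova \textbf{241} (2003).

\bibitem{QUILLEN} D.~Quillen, \emph{Higher algebraic $K$-theory I}, Lecture Notes in Math. \textbf{341}, Springer, 1973.

\bibitem{SCHAEPPI} D.~Sch\"appi, \emph{A counterexample to the Hermite ring conjecture}, arXiv preprint, November 2023.

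\bibitem{SUSLIN} A.~A. Suslin, \emph{Torsion in $K_2$ of fields}, $K$-Theory \textbf{1} (1987).

\end{thebibliography}

\end{document}
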